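\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\crs}{\operatorname{cr}}
\newcommand{\bi}{\operatorname{bi}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}
\newcommand{\problem}[3]{\begin{center}\fbox{\parbox{.92\textwidth}{\textsc{#1}\\
\emph{Input:} #2\\ \emph{Task:} #3}}\end{center}}

\title{Hamiltonian and Longest Cycles in Digraphs\\ of Bounded Independence Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The independence number of a digraph is the largest size of a set of pairwise
non-adjacent vertices. By a theorem of Gallai and Milgram from 1960, a digraph of
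independence number $a$ can be covered by at most $a$ disjoint paths. How hard is it to
decide whether one cycle suffices? For $a=1$ the problem is easy, but no polynomial
algorithm was known even for $a=2$. We prove that for every fixed $a$, Hamiltonicity can be
decided in polynomial time, and a longest cycle and a longest path can be found as well.
More generally, for fixed $a$ and $k$ we find in polynomial time $k$ disjoint paths with
prescribed ends that cover as many vertices as possible.
\end{abstract}

\section{Introduction}

The \emph{independence number} $\alpha(D)$ of a digraph $D$ is that of its underlying graph.
Our starting point is the following classical result.

\begin{theorem}[Gallai and Milgram~\cite{GM}]
The vertices of every digraph $D$ can be partitioned into at most $\alpha(D)$ directed paths.
\end{theorem}

Such a partition can be found in polynomial time. A digraph of small independence number is
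thus always close to being Hamiltonian, and one may ask whether the remaining gap can be
decided efficiently. If $\alpha(D)=1$, that is, if $D$ is \emph{semicomplete}, then $D$ is
Hamiltonian exactly when it is strongly connected~\cite{Camion}. If $\alpha(D)=2$, strong
connectivity gives a Hamiltonian path~\cite{CM} but not a Hamiltonian cycle. To our
knowledge, the existence of a polynomial algorithm has been open already in this case;
see~\cite{BG} for background. We settle the question for every fixed independence number.

\begin{theorem}\label{thm:cycle}
For every fixed $a$, a longest cycle and a longest path of a digraph $D$ with
$\alpha(D)\le a$ can be found in polynomial time. In particular, \textsc{Hamiltonian Cycle}
and \textsc{Hamiltonian Path} are solvable in polynomial time on these digraphs.
\end{theorem}

The proof is by induction on $a$, which requires a more general problem.

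\problem{Longest $k$-Linkage}{A digraph $D$ and pairwise disjoint pairs of vertices
$(x_1,y_1),\dots,(x_k,y_k)$, where $x_i=y_i$ is allowed.}{Find disjoint $(x_i,y_i)$-paths,
$1\le i\le k$, with the maximum total number of vertices, or report that there are no such
paths.}

\begin{theorem}\label{thm:link}
For all fixed $a$ and $k$, \textsc{Longest $k$-Linkage} is solvable in deterministic
polynomial time on digraphs with $\alpha(D)\le a$.
\end{theorem}

The degree of the polynomial depends on $a$ and $k$ and is very large.

\medskip\noindent\textbf{Related work.}
On undirected graphs, Hamiltonicity is polynomial for bounded independence number~\cite{JK}
and even fixed-parameter tractable in this parameter~\cite{FGSS}. On semicomplete digraphs,
Bang-Jensen, Manoussakis and Thomassen~\cite{BMT} gave a polynomial algorithm for a
Hamiltonian path with prescribed ends. Longest such paths were recently studied by Bai, Yan
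and Zhou~\cite{BYZ}. With no requirement on the number of covered vertices, $k$ disjoint
paths can be found in polynomial time in semicomplete digraphs. This is due to Bang-Jensen
and Thomassen~\cite{BT} for $k=2$ and to Chudnovsky, Scott and Seymour~\cite{CSS1} for fixed
$k$. The latter authors extended it to digraphs partitioned into boundedly many semicomplete
parts~\cite{CSS2}. Bounded independence number does not guarantee such a partition. Fradkin
and Seymour~\cite{FS} solved the arc-disjoint problem for bounded independence number.

Recent structural work gives sufficient conditions. Digraphs of bounded independence number
and large connectivity have Hamiltonian cycles and are highly linked~\cite{Arc}; see
also~\cite{LN} for a more restrictive independence parameter. Our theorems assume no
connectivity.

\subsection{Our approach}

Our use of rerouting has an analogue in the algorithm of Fomin, Golovach, Lokshtanov, Panolan, Saurabh
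and Zehavi for long cycles above degeneracy~\cite{FGLPSZ}. They show that a cycle can be
rerouted in a dense core with no loss of vertices. As a result, only a bounded system of
segments attached to the core matters, and this system can be searched for.

Our digraphs need not have an almost complete core. Its role is taken by cyclic sequences of
vertex sets in which each set sends all arcs to the next. Lemma~\ref{lem:reroute} reroutes a
solution along such a sequence, keeping its vertices and its ends, so that it crosses a given
cut less often. We use it to find sets that a solution meets in boundedly many segments.
These segments may be long, so we find them by dynamic programming rather than color coding.
As in~\cite{CSS1,CSS2}, the table is indexed by sets described by boundedly many vertices.

To show that the table reaches a solution, we move a set $X$ from $\emptyset$ to $V(D)$. The
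set may shrink along the way, and the solution keeps changing. Two kinds of moves are used.
\begin{itemize}
\item If every large subset of a set lies partly on a core, then this set can be added to
$X$ or removed from it one vertex at a time (Lemma~\ref{lem:transfer}).
\item A set of smaller independence number can be added at once, by induction. We choose it
to absorb the arcs on which the solution leaves $X$ (Lemma~\ref{lem:absorb}).
\end{itemize}
A bounded number of moves resets both the number of segments and the length of the
description of $X$ to fixed constants. Hence neither grows during the process.

Besides the sources above, we use the inductive proof of the Gallai--Milgram theorem (see
\cite{BM}), the sweep of an acyclic digraph from~\cite{FHW}, and the fractional domination
bound of~\cite{HLNT}. Lemma~\ref{lem:twostep} is a version for sets of the quasi-kernel
theorem of Chv\'atal and Lov\'asz~\cite{CL}. Path partitions and almost dominating sets were
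combined earlier, for tournaments, in~\cite{KLOP}.

\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:pre} collects tools, and Section~\ref{sec:seg} contains the algorithm and the
rerouting lemma. Section~\ref{sec:core} studies cores. The theorems are proved in
Section~\ref{sec:final}. Sections~\ref{sec:hard} and~\ref{sec:concl} discuss limits and
open questions.

\section{Preliminaries}\label{sec:pre}

Digraphs are finite, with no loops or parallel arcs; opposite arcs are allowed. Paths and
cycles are directed. We fix $a,k\ge1$ and a digraph $D$ with vertex set $V$ and
$\alpha(D)\le a$.

A \emph{linkage} is a family of vertex-disjoint paths. Its \emph{pattern} is the set of pairs
(first vertex, last vertex) of its paths. A \emph{solution} is a linkage with the input
pattern and the maximum number of vertices. For a linkage $L$ and $X\subseteq V$, the paths
of the induced linkage $L[X]$ are the \emph{segments} of $L$ in $X$. An arc \emph{crosses} $X$
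if exactly one of its ends is in $X$, and $\crs(L,X)$ is the number of such arcs of $L$. If
$c$ arcs of a solution leave $X$, then it has at most $c+k$ segments in $X$, and
$\crs(L,X)\le2c+k$. Given a vertex coloring, $\bi(L)$ is the set of arcs of $L$ whose ends have
different colors.

We write $A\to B$, and say that $A$ \emph{dominates} $B$, if every vertex of $A$ has an arc to
every vertex of $B$. A \emph{chain} is a sequence $A_1\to A_2\to\dots\to A_r$. Let
$\In(Z)=\{v:\{v\}\to Z\}$. Let $N^-_d(Z)$ be the set of vertices with at least $d$
out-neighbors in $Z$, and $N^+_d(Z)$ the set of those with at least $d$ in-neighbors in $Z$.
Put
\[
M_d(Z)=V\setminus(N^-_d(Z)\cup N^+_d(Z)),\qquad N^-_d(\cA)=\bigcup_{Z\in\cA}N^-_d(Z).
\]

\begin{lemma}\label{lem:GM}
Color $V$ with $c$ colors, and let $P$ be a linkage with $ca+1$ paths. There is a linkage $P'$
with $ca$ paths on the same vertices such that its first vertices are first vertices of $P$,
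its last vertices are last vertices of $P$, $\bi(P')\subseteq\bi(P)$, and $P\cup P'$ is acyclic.
\end{lemma}
\begin{proof}
We use induction on the number of vertices of $P$. Some $a+1$ last vertices share a color, so
a monochromatic arc $uv$ joins two last vertices. If $v$ forms a path by itself, add $uv$.
Otherwise delete $v$, making its predecessor $v^-$ a last vertex, and apply induction.
Exactly one last vertex ceases to be last. If $v^-$ is still last, add $v^-v$. If not, then $u$
is still last, and we add $uv$. In all cases $v$ is a sink of $P\cup P'$, so the union is
acyclic.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $Z_0,\dots,Z_a$ be sets of size $4ad$, not necessarily disjoint. Then
$\alpha(D[M_d(Z_0)])<a$. Moreover, for some $i<j$, the set $Z_j$ has $d$ vertices in
$N^-_d(Z_i)$ or $d$ vertices in $N^+_d(Z_i)$.
\end{lemma}
\begin{proof}
A vertex of $M_d(Z_i)$ is equal or adjacent to fewer than $2d$ vertices of $Z_i$. So an
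independent $a$-subset of $M_d(Z_0)$ could be extended by a vertex of $Z_0$. If the second claim
fails, each $Z_j$ has more than $2ad$ vertices in $\bigcap_{i<j}M_d(Z_i)$. Choosing such
vertices greedily from $Z_a,Z_{a-1},\dots,Z_0$ gives an independent set of size $a+1$.
\end{proof}

By the K\H{o}v\'ari--S\'os--Tur\'an theorem~\cite{KST}, there is $d(m)$ such that for
$d\ge d(m)$, every bipartite graph with sides of sizes $d$ and $4ad$ and at least $d^2$ edges
contains $K_{m,m}$. Put $R(m)=4a\,d(m)$. Lemma~\ref{lem:dense} gives the following.
\begin{itemize}
\item[(R)] Among any $a+1$ sets of size $R(m)$, with repetitions allowed, there are two such
that an $m$-subset of one dominates an $m$-subset of the other.
\end{itemize}

\begin{lemma}\label{lem:twostep}
Every family $\cT$ of sets of size $R(R(w))$ has a subfamily $\cT_0$, of size bounded in terms
of $a$ and $w$, with the following property. For each $W\in\cT$ there is a chain of $w$-sets
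$W'\to Z\to H$ such that $W'\subseteq W$ and $H$ is contained in a member of $\cT_0$.
\end{lemma}
\begin{proof}
Consider any digraph of independence number at most $a$ with nonnegative vertex weights. By
double counting, some vertex has at least as much weight on its in-neighbors as on its
out-neighbors. Delete it with all its neighbors and repeat. This stops within $a$ steps, so
\begin{itemize}
\item[(W)] some closed in-neighborhood carries at least $1/(2a)$ of the total weight.
\end{itemize}
By the minimax theorem, some probability distribution therefore gives weight at least $1/(2a)$
to every closed out-neighborhood.

Assume $\cT\ne\emptyset$. Say that a set \emph{$r$-points} to another if an $r$-subset of the
first dominates an $r$-subset of the second. By (R), this relation on sets of size $R(r)$ is
reflexive and has independence number at most $a$. Let $\mu$ be a distribution as above for
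$R(w)$-pointing on $\cT$.

Consider all pairs $(U,Y)$ with $U\in\cT$ and $Y$ an $R(w)$-subset of $U$. Give $(U,Y)$ weight
$\mu(U)$; the total weight is at most $2^{R(R(w))}$. Call $(U,Y)$ \emph{covered} by $(U',Y')$ if
$Y$ $w$-points to $Y'$. Applying (W) repeatedly to the uncovered weight, we select boundedly
many pairs that leave weight less than $1/(2a)$ uncovered. Their first components form $\cT_0$.

For $W\in\cT$, the pairs $(U,Y)$ such that an $R(w)$-subset of $W$ dominates $Y$ have total
weight at least $1/(2a)$. One of them is covered, which gives the chain, with $Z\subseteq Y$.
\end{proof}

\section{Segments and rerouting}\label{sec:seg}

\subsection{The table of segments}

Fix a linear order on $V$. A set $X$ is \emph{$q$-simple} if there is a set $I$ of at most $q$
vertices such that whether $v\in X$ depends only on the in-neighbors of $v$ in $I$, its
out-neighbors in $I$, and the vertices of $I$ that precede it. For fixed $q$, these sets can
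be listed in polynomial time. The sets $N^\pm_d(Z)$ are $|Z|$-simple, and initial intervals of
the order are $1$-simple. A Boolean combination of a $q$-simple and a $q'$-simple set is
$(q+q')$-simple.

Two linkages are \emph{$p$-close} if they have the same vertices and their union becomes
acyclic after deleting at most $p$ arcs.

\begin{lemma}\label{lem:close}
Fix $p$. Given a linkage $Q$ with at most $p$ paths, one can compute in polynomial time a list
of linkages with vertex set $V(Q)$ whose patterns include those of all linkages that have at
most $p$ paths and are $p$-close to $Q$.
\end{lemma}
\begin{proof}
For every union $I$ of at most $2p$ subpaths of $Q$ and every pattern with at most $2p$ pairs,
keep at most one linkage with vertex set $I$ and this pattern. Start from the empty linkage.
Extend kept linkages in all ways by one vertex and at most two arcs incident with it.

Let $Q'$ have at most $p$ paths, and let $(Q\cup Q')-F$ be acyclic with $|F|\le p$. Each initial
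interval $I$ of a topological order meets every path of $Q-F$ and of $Q'-F$ in an initial
subpath. Hence $I$ is a union of at most $2p$ subpaths of $Q$, and $Q'[I]$ has at most $2p$
paths. By induction on $|I|$, a linkage on $I$ with the pattern of $Q'[I]$ is kept.
\end{proof}

We now describe the algorithm, assuming Theorem~\ref{thm:link} for $a-1$ and every number of
pairs. For independence number $0$ there is nothing to prove. Let $p=p(a,k)$ be a large
constant.

The table has a cell $(X,\pi)$ for each $p$-simple set $X$ and each pattern $\pi$ with at most
$p$ pairs. A cell is empty or holds a linkage in $D[X]$ with pattern $\pi$. A linkage
\emph{offered} for $X$ is stored in its cell if that cell exists and is empty or holds a
linkage with fewer vertices. We offer the empty linkage for $\emptyset$. Whenever $Q$ is stored
for $X$, we apply three rules.
\begin{enumerate}
\item For each $v\in X$, offer $Q-v$ for $X\setminus\{v\}$.
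\item Consider each $p$-simple $X'\supseteq X$ such that $\Delta=X'\setminus X$ is a single
vertex or has $\alpha(D[\Delta])<a$. For each pattern with at most $p$ pairs, compute a longest
linkage $Q'$ in $D[\Delta]$ with this pattern, if there is one. Offer for $X'$ all linkages
obtained from $Q\cup Q'$ by adding arcs from last vertices to first vertices.
\item Offer for $X$ all linkages in the list of Lemma~\ref{lem:close}.
\end{enumerate}
There are polynomially many cells and each changes at most $|V|+1$ times, so the running time
is polynomial. The output is the content of the cell of $V$ and the input pattern.

From now on we assume that a solution exists, and we refer to the final table.

\begin{definition}[Known solution]
A solution $L$ is \emph{known on $X$} if the cell of $X$ and the pattern of $L[X]$ holds a
linkage with at least as many vertices as $L[X]$.
\end{definition}

Substituting this linkage for $L[X]$ gives another solution known on $X$. We call this
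\emph{normalizing} $L$; it changes only arcs with both ends in $X$. Provided that the sets
involved are $p$-simple and contain at most $p$ segments, the three rules give the following.
\begin{itemize}
\item[(K1)] A normalized solution known on $X$ is known on $X\setminus\{v\}$.
\item[(K2)] A solution known on $X$ is known on each $X'$ as in rule 2.
\item[(K3)] Every solution that is $p$-close to a normalized solution known on $X$ is known
on $X$.
\end{itemize}
Every solution is known on $\emptyset$. We must show that some solution is known on $V$.

\medskip\noindent\textbf{Convention on $p$.}
In each lemma about a solution $L$ known on $X$, we assume that $X$ is $q$-simple, that
$\crs(L,X)\le c_0$, and that $p$ is large in terms of $a,k,q,c_0$ and the constants in the
statement. The provisos above then hold throughout its proof. No other constant depends on
$p$. The final proof uses only values that depend on $a$ and $k$, so $p$ can be chosen last.

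\subsection{Rerouting along a circuit}

\begin{definition}[Circuit]
Let $L$ be a solution. A \emph{vertex node} is a set of vertices; its \emph{entry} and
\emph{exit} are the set itself. An \emph{arc node} is a set of arcs of $L$; its \emph{entry} is
the set of their heads and its \emph{exit} is the set of their tails. A \emph{circuit of width
$w$} is a cyclic sequence of nodes of size at least $w$ in which the exit of each node
dominates the entry of the next. An arc from an exit to the next entry is a \emph{link}.
\end{definition}

The nodes need not be disjoint. Put
\[
c=a+3,\qquad b=ca+1,\qquad \ell=(a+3)(2a+4),\qquad N=\ell kb+1.
\]

\begin{lemma}\label{lem:reroute}
There is $w=w(a,k)$ with the following property. Let $L$ be known on $X$. Color $V$ with at
most $c$ colors so that $X$ is a color class. Consider a circuit of width $w$ with at most
$\ell$ nodes whose arc nodes lie in $\bi(L)$. Let $E\subseteq\bi(L)$ be such that the exit of
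the first node consists of tails of arcs of $E$, or its entry consists of heads of arcs of $E$.
Then there are a solution $L'$ known on $X$, a set $E^-\subseteq E$ and a set $E^+$ of links
with
\[
\bi(L')\subseteq(\bi(L)\setminus E^-)\cup E^+,\qquad |E^+|<N\le|E^-|.
\]
\end{lemma}
\begin{proof}
Normalize $L$; this does not change $\bi(L)$. Put $n_0=N\cdot(\ell b)!$. Shrinking the nodes
by a factor of at most $2c^2$, we may assume that every entry and every exit is monochromatic,
and that each vertex node lies on $L$ or is disjoint from it. Call nodes of the latter kind
\emph{free}. The first node is not free.

\smallskip\noindent\emph{Step 1: tracks.}
We assign one subpath of $L$, called a \emph{track}, to each arc node, and $b$ tracks to each
non-free vertex node. The $h\le\ell b$ tracks are to be pairwise disjoint, and each is to contain
$3n_0$ exit vertices of its node, its \emph{marks}. To find them, write the paths of $L$ one after
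another. Repeatedly cut off the shortest initial interval with $3n_0k$ exit vertices of a node
that still needs a track. The part of this interval on one of the $k$ paths serves as the track.
Each node in need loses at most $3n_0k$ exit vertices per cut, so this succeeds for large $w$.

Each track contains disjoint subpaths, its \emph{slots}, numbered $1,\dots,n_0$ in order. For a
vertex node, slot $\nu$ runs from mark $3\nu-2$ to mark $3\nu$, so its interior is nonempty. For
an arc node, slot $\nu$ is the arc leaving mark $3\nu-2$.

\smallskip\noindent\emph{Step 2: operations.}
Operation $\nu$ acts on the $h$ slots numbered $\nu$. At an arc node, delete the arc of the slot.
At a non-free vertex node, apply Lemma~\ref{lem:GM} to the interiors of its $b$ slots. One first
vertex of an interior ceases to be first, and one last vertex ceases to be last. Delete the slot
arc entering the former and the slot arc leaving the latter. Each non-free node now has one exit
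vertex that lost its outgoing arc and one entry vertex that lost its incoming arc. Join each
such exit vertex by links to the entry vertex of the next non-free node, using a fresh vertex
of every free node in between.

The operation replaces the $h$ slots by $h$ disjoint paths that cover their vertices and have the
same sets of first and last vertices. It thus induces a permutation $\sigma_\nu$ of the tracks.
Two of the products $\sigma_{jN}\cdots\sigma_1$, $0\le j\le(\ell b)!$, coincide. So some block of at
least $N$ consecutive operations has the identity as its product. Perform this block. The
tracks are replaced by paths with the same ends, and we obtain a linkage with the input pattern
that covers $V(L)$. Since $L$ is a solution, there were no free nodes and the new linkage is a
solution.

Let $E^-$ consist of the arcs of $E$ deleted at the first node; there are at least $N$. All new
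bichromatic arcs are links, and there are at most $\ell n_0$ of them. Delete the added links and
the first and last arcs of all slots from the union of the two solutions. What remains is acyclic
by Lemma~\ref{lem:GM}. By (K3), the new solution is known on $X$.

\smallskip\noindent\emph{Step 3: removing links.}
Suppose that the current solution uses more than $kb$ links from some exit $U$ to the next entry
$W$, where $U$ and $W$ have different colors. Normalize it. One path contains $b+1$ such links
$u_0w_0,\dots,u_bw_b$, in this order. Delete them and apply Lemma~\ref{lem:GM} to the $b$ subpaths
from $w_{i-1}$ to $u_i$. We get $b-1$ paths from $W$ to $U$. As $U\to W$, they can be joined by
$b$ links into a path from $u_0$ to $w_b$.

This step decreases the number of bichromatic arcs, creates none except links, and does not
increase the number of arcs crossing $X$. The result is known on $X$ by (K3). When no further
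step applies, at most $\ell kb<N$ bichromatic links are used. They form $E^+$.
\end{proof}

\section{Cores and rigid sets}\label{sec:core}

With $w$ from Lemma~\ref{lem:reroute}, put
\[
m=2w+2,\quad y=4am,\quad s=\max\{d(m),\,2a2^y(m+y)\},\quad z=4as,\quad t=4az.
\]

\begin{definition}[Core, rigid set, null set]
A \emph{core} is a cyclic chain $Z_1\to\dots\to Z_r\to Z_1$ of $m$-sets with $2\le r\le2a+4$. A set
is \emph{rigid} if it contains no member of a core. A set is \emph{$K$-null} if its rigid subsets
have size at most $K$.
\end{definition}

Subsets of rigid sets are rigid. Hence the union of a $K$-null and a $K'$-null set is
$(K+K')$-null.

\subsection{Rigid sets}

\begin{lemma}\label{lem:short}
Let $S_0\to\dots\to S_n$ be a chain of rigid $s$-sets.
\begin{itemize}
\item[(i)] If $n\ge1$, no $m$-subset of $S_n$ dominates an $m$-subset of $S_0$.
\item[(ii)] There is a chain of at most $2a$ sets of size $m$, each contained in some $S_i$, that
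starts inside $S_0$ and ends inside $S_n$.
\end{itemize}
\end{lemma}
\begin{proof}
We prove both claims by induction on $n$. If (i) fails, the two $m$-sets form a core: by
themselves if $n=1$, and with the chain given by (ii) for $S_1,\dots,S_{n-1}$ otherwise. This
contradicts rigidity.

For (ii), process $S_0,\dots,S_n$ in order and maintain a stack $G_1,\dots,G_r$ of $y$-subsets of
processed sets. Here $G_1\subseteq S_0$, and $G_r$ lies in the set processed last. We require that
an $m$-subset of $G_i$ dominates $G_{i+1}$, and that $G_j\subseteq M_m(G_i)$ for $j\ge i+2$.
Lemma~\ref{lem:dense}, applied to $G_1,G_3,\dots$, shows that $r\le2a$.

Let $S$ be the next set. By (i) for subchains, at most $2a2^ym$ of its vertices lie in
$\bigcup_iN^-_m(G_i)$; discard them. For each other vertex, record the least $i$ such that it has
$m$ in-neighbors in $G_i$, and a set of $m$ such in-neighbors. This $i$ exists because $G_r\to S$.
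By the choice of $s$, some $y$-set $G'$ of vertices has the same record. The new stack is
$G_1,\dots,G_i,G'$. At the end, the dominating $m$-subsets and any $m$-subset of the top set form
the chain.
\end{proof}

By (i), domination is an acyclic relation on rigid $s$-sets. Fix a \emph{rank} function on them
that strictly increases along this relation. Put $K_0=t(1+a2^t)$.

\begin{lemma}\label{lem:kernel}
Every family $\cD$ of rigid $t$-sets has a subfamily $\cA$ of size at most $a$, called a
\emph{kernel}, with the following property. If all rigid $t$-subsets of a set $B$ belong to $\cD$,
then $B\setminus N^-_z(\cA)$ is $K_0$-null.
\end{lemma}
\begin{proof}
Put $V_0=V$. As long as $V_{i-1}$ contains a member of $\cD$, choose such a member $G_i$ for which
the least rank of an $s$-subset is largest, and put $V_i=V_{i-1}\cap M_z(G_i)$. By
Lemma~\ref{lem:dense}, this stops after $r\le a$ steps. Let $\cA=\{G_1,\dots,G_r\}$.

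Let $U\subseteq B\setminus N^-_z(\cA)$ be rigid. Fewer than $t$ of its vertices lie in $V_r$. Each
other vertex lies, for some $i$, in $V_{i-1}$ and is dominated by an $s$-subset $S$ of $G_i$. If $t$
vertices shared $i$ and $S$, they would form a member of $\cD$ inside $V_{i-1}$ all of whose
$s$-subsets have larger rank than $S$. This contradicts the choice of $G_i$. So $|U|\le K_0$.
\end{proof}

\subsection{Null sets}

Rerouting leaves a few links behind, and these could accumulate over many applications. The next
lemma lets us confine them.

\begin{lemma}\label{lem:anchor}
For every $K$ there is $K'$ such that for every $K$-null set $B$ there is a set $A$ of at most $K'$
vertices with the following property. Every $K'$-subset of $B$ contains the first node of a circuit
of width $w$ that consists of at most $\ell$ vertex nodes and whose links all meet $A\cup B$.
\end{lemma}
\begin{proof}
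Put $m'=R(R(w))$. For a $w$-set $Y$, let $\cT(Y)$ be the family of $m'$-sets $W$ that start a chain
$W\to Y_1\to\dots\to Y_j=Y$ with $w$-sets $Y_i$ and $1\le j\le2a+6$. Apply Lemma~\ref{lem:twostep} to
$\cT(Y)$, and put into $A(Y)$ the vertices of one such chain for each member of $\cT_0$. Then every
$W\in\cT(Y)$ has a chain of at most $2a+9\le\ell$ sets of size $w$,
\begin{equation}\label{eq:return}
W'\to Z\to H\to Y_1\to\dots\to Y,\qquad W'\subseteq W,
\end{equation}
in which all sets from $H$ on lie in $A(Y)$. Add to $A(Y)$ the set obtained in the same way with all
arcs of $D$ reversed. The size of $A(Y)$ is bounded in terms of $a$ and $k$.

By Ramsey's theorem, choose $n_1$ so that any $n_1$ vertices of $D$ include $K+1$ that can be
ordered with an arc from each to all later ones. By the bipartite Ramsey theorem, choose $u$ so that
any $n_1$ sets of size $u$ have pairwise disjoint $m'$-subsets such that, from any of these subsets
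to any other, either all arcs or no arcs are present.

Start with $A=\emptyset$. As long as some $u$-subset $U_i$ of $B$ contains no first node as required,
select it and add to $A$ the sets $A(Y)$ for all $w$-subsets $Y$ of $U_i$. It suffices to show that
fewer than $n_1$ sets are selected.

Otherwise take subsets $U_i'\subseteq U_i$, $1\le i\le n_1$, as in the choice of $u$, and a vertex
from each. Order $K+1$ of these vertices as in the choice of $n_1$. Each of the corresponding sets
$U_i'$ dominates all later ones. Since $B$ is $K$-null, these $K+1$ vertices include a member $Z_1$
of a core $Z_1,\dots,Z_r$. Let $Z^-$ be the first $w$ and $Z^+$ the last $w$ vertices of $Z_1$. Let
its two middle vertices lie in $U'_i$ and $U'_j$, in this order. Then
\[
U'_j\to Z^+\to Z_2\to\dots\to Z_r\to Z^-\to U'_i\to U'_j.
\]
Suppose $i<j$, and let $Y$ be a $w$-subset of $U'_i$. Then $U'_j\in\cT(Y)$. As $Y\to U'_j$, the chain
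\eqref{eq:return} for $W=U'_j$ closes into a circuit. Its first node lies in $U_j$ and all its links
meet $A(Y)\cup B$. This contradicts the selection of $U_j$. The case $j<i$ follows by reversing all
arcs.
\end{proof}

\begin{lemma}\label{lem:clean}
Let $B,A,K'$ be as in Lemma~\ref{lem:anchor}. Let $L$ be known on $X$, and color $V$ with at most
three colors so that $X$ is a color class. There is a solution $L'$ known on $X$ such that every arc
of $\bi(L')$ avoiding $A\cup B$ belongs to $L$, and at most $2K'$ arcs of $\bi(L')$ meet $B$.
\end{lemma}
\begin{proof}
Among the solutions known on $X$ that have the first property and cross $X$ at most
$\crs(L,X)+4K'+N$ times, choose $L'$ with $|\bi(L')|$ minimum.

Suppose that a set $E\subseteq\bi(L')$ consists of more than $2K'$ arcs meeting $B$. Then $B$ contains
$K'$ of their tails or $K'$ of their heads. Lemmas~\ref{lem:anchor} and~\ref{lem:reroute} give a
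solution known on $X$ with the first property and fewer bichromatic arcs.

If all arcs of $E$ cross $X$, this solution also crosses $X$ less often, a contradiction. So at most
$2K'$ crossing arcs of $L'$ meet $B$. At most $2K'$ arcs meet $A$, and hence
$\crs(L',X)\le\crs(L,X)+4K'$. For an arbitrary $E$, the new solution has fewer than $N$ additional
crossing arcs, which is again a contradiction.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $X$ and $X'$ be $q$-simple sets with a $K$-null symmetric difference, and let $L$ be known on $X$.
Then some solution $L'$ is known on $X'$ and satisfies $\crs(L',X')\le\crs(L,X)+4K'$, where $K'$ is
given by Lemma~\ref{lem:anchor}.
\end{lemma}
\begin{proof}
Let $B$ be the symmetric difference, and fix $A$ as in Lemma~\ref{lem:anchor}. Change the membership
of the vertices of $B$ one at a time, in the fixed order of $V$. All intermediate sets are
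$(2q+1)$-simple. For each change, normalize and use (K1) or (K2). Then apply Lemma~\ref{lem:clean},
with the new set and its complement as colors. At all times, every crossing arc that avoids $A\cup B$
is an arc of $L$ crossing $X$. So the stated bound holds after every step.
\end{proof}

\section{Putting the pieces together}\label{sec:final}

The next lemma enlarges $X$ by a set of smaller independence number. It absorbs the arcs on which the
solution leaves $X$ from $N^-_z(G)$. Note that $K_1$ does not depend on $K$, and $K^*$ does not depend
on $q$ or on $\crs(L,X)$.

\begin{lemma}\label{lem:absorb}
There are $K_1=K_1(a,k)$ and, for every $K$, a constant $K^*=K^*(a,k,K)$ with the following property.
Let $L$ be known on a $q$-simple set $X$. Let $G\to S$, where $|G|=t$, $|S|=z$, and
$N^-_s(S)\setminus X$ is $K$-null. Then there are a family $\cB\ni G$ of at most $a^2+a+1$ sets of size
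$t$, a $(q+K_1)$-simple set $X'$, and a solution $L'$ known on $X'$ such that
\begin{itemize}
\item[(a)] $X\subseteq X'\subseteq X\cup N^-_z(\cB)$;
\item[(b)] $N^-_s(\cB)\setminus(X\cup N^-_z(\cB))$ is $K_1$-null;
\item[(c)] $N^-_z(\cB)\setminus X'$ is $K^*$-null;
\item[(d)] all but at most $K^*$ arcs of $L'$ leaving $X'$ are arcs of $L$ that leave $X$ and have their
tails outside $N^-_z(G)$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $F=G\cup S$. Call a solution \emph{admissible} if it is known on $X$ and each of its arcs that
crosses $X$ and avoids $F$ belongs to $L$. Such a solution crosses $X$ at most $\crs(L,X)+2|F|$ times.

\smallskip\noindent\emph{Layers.}
Given an admissible solution, put $X_0=X$, $\cA_0=\{G\}$ and $\Lambda_0=X\cap N^-_z(G)$. For
$j=0,\dots,a+1$, proceed as follows.
\begin{itemize}
\item Assign to each vertex of $\Lambda_j$ a \emph{type}: a $z$-subset of a member of $\cA_j$ that the
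vertex dominates.
\item Let $E_j$ be the set of arcs of the solution from $\Lambda_j$ to $V\setminus X_j$ that avoid $F$.
\item A \emph{seed} is a rigid $t$-set of heads of arcs of $E_j$ whose tails have the same type. For
$j=0$, every rigid $t$-subset of $V\setminus X$ that dominates an $s$-subset of $G$ is also a seed.
\item Let $\cD_{j+1}$ be the smallest family that contains the seeds and contains every rigid
$t$-subset of $V\setminus X_j$ that dominates an $s$-subset of one of its members.
\item Let $\cA_{j+1}$ be a kernel of $\cD_{j+1}$, and put
\[
X_{j+1}=X_j\cup N^-_s(\cA_{j+1}),\qquad \Lambda_{j+1}=N^-_z(\cA_{j+1})\setminus X_j.
\]
\end{itemize}
Types and kernels are chosen by a fixed rule. Thus $X_{j+1}$ and $\Lambda_{j+1}$ depend on the solution
only through $E_0,\dots,E_j$.

Let $B_0$ be the union of the following sets, for $0\le j\le a+1$:
\[
\{\text{heads of }E_j\}\setminus X_{j+1},\qquad
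X_{j+1}\setminus(X_j\cup\Lambda_{j+1}),\qquad
N^-_s(G)\setminus(X\cup\Lambda_1).
\]
Each is $a2^tK_0$-null by Lemma~\ref{lem:kernel}. For the first, apply that lemma to the heads
belonging to each type. For the second, apply it to $\In(Z)\setminus X_j$ for each $s$-subset $Z$ of a
member of $\cA_{j+1}$. For the third, apply it to $\In(Z)\setminus X$ for each $s$-subset $Z$ of $G$. So
$B_0$ is $K_1$-null for a suitable $K_1(a,k)$.

Choose an admissible solution $L_1$ with $(|E_0|,\dots,|E_{a+1}|)$ lexicographically least, and use its
layers from now on.

\smallskip\noindent\textbf{Claim 1.} \emph{There is no circuit of width $m$ with at most $\ell$ nodes,
with arc nodes in $\bigcup_jE_j$ and first node in some $E_i$, in which every link meets $F$ or has both
ends outside $X_{\max\{i-1,0\}}$.}

Otherwise apply Lemma~\ref{lem:reroute} with $E=E_i$. Use the $a+3$ colors $X_0$, $X_j\setminus X_{j-1}$
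for $1\le j\le a+1$, and $V\setminus X_{a+1}$. The new solution is admissible. With respect to the old
layers, no $E_j$ with $j<i$ gains an arc, and $|E_i|$ decreases. Consider the least $j\le i$ for which
$E_j$ changes. The layers up to index $j$ are the same for both solutions, and $|E_j|$ decreases. This
contradicts the choice of $L_1$.

\smallskip\noindent\emph{Routes.}
Let $W\in\cD_{j+1}$. Fix members $W=W_0,W_1,\dots,W_n$ of $\cD_{j+1}$ such that $W_n$ is a seed and each
$W_{i-1}$ dominates an $s$-subset $S_i$ of $W_i$. If $n\ge1$, apply Lemma~\ref{lem:short}(ii) to
$S_1\to\dots\to S_n$. We see that every $m$-subset $Y$ of $W$ starts a chain of at most $2a+1$ sets of size
$m$ outside $X_j$ that ends inside $W_n$. For $n=0$, this chain is $Y$ alone.

If $W_n$ is a seed of heads, replace the last set by the arc node of the arcs of $E_j$ entering it, and
let $Z(W)$ be the common type of the tails for $W_n$. Otherwise $j=0$, and we let $Z(W)$ be an $s$-subset of
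$G$ dominated by $W_n$. Call the resulting sequence of nodes the \emph{route from $Y$}. Its first entry is
$Y$ and its last exit dominates $Z(W)$. The set $Z(W)$ lies in a member of $\cA_j$ and does not depend on
$Y$. So the route can be continued by the route from any $m$-subset of $Z(W)$, as long as $j\ge1$.

\smallskip\noindent\textbf{Claim 2.} \emph{$\cA_{a+2}=\emptyset$, and so $X_{a+2}=X_{a+1}$.}

Otherwise take $G_{a+2}\in\cA_{a+2}$. For $j=a+1,\dots,1$, put $Z_j=Z(G_{j+1})$ and let $G_j\in\cA_j$ contain
$Z_j$. Each $Z_j$ has size $z=4as$ and avoids $X_{j-1}$. Hence it avoids $N^-_s(Z_i)$ for $1\le i<j$. By
Lemma~\ref{lem:dense} and $s\ge d(m)$, there are $1\le i<j\le a+1$ and $m$-sets $Y_i\subseteq Z_i$,
$Y_j\subseteq Z_j$ with $Y_i\to Y_j$.

Follow routes from $Y_j$ through $m$-subsets of $Z_{j-1},\dots,Z_{i+1}$, and close the sequence by the vertex
node $Y_i$. This is a circuit with an arc node in $E_i$, and all its entries and exits avoid $X_{i-1}$. It
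contradicts Claim~1.

\smallskip\noindent\textbf{Claim 3.} \emph{For $1\le j\le a+1$, we have
$|\Lambda_j\cap N^+_s(S)|\le a2^{t+z}m$.}

Otherwise there are an $m$-set $Y\subseteq\Lambda_j$ of vertices of the same type and an $m$-set
$S'\subseteq S$ with $S'\to Y$. Start with $Y$, pass to an $m$-subset of its type, and follow routes down to
an $m$-subset of $G$. Close the sequence by $S'$, using $G\to S$. This circuit has at most
$(a+1)(2a+1)+3\le\ell$ nodes, and each link meets $F$ or has both ends outside $X$.

By Claim~1, it has no arc node in $E_0$ or $E_1$. Then $j=1$ and it has no arc node at all. It is therefore a
core, of at most $2a+4$ sets, with a member inside a rigid set from $\cA_1$. This is impossible.

\smallskip\noindent\emph{The new set.}
Put
\[
\cB=\cA_0\cup\dots\cup\cA_{a+1},\qquad
\Delta=(\Lambda_1\cup\dots\cup\Lambda_{a+1})\cap M_s(S),\qquad X'=X\cup\Delta.
\]
Then (a) holds, and $X'$ is $(q+K_1)$-simple once $K_1\ge t(a^2+a+1)+z$. The set in (b) is contained in $B_0$.

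Let $B=B_0\cup F\cup(X_{a+1}\setminus X')$. A vertex of $X_{a+1}\setminus X'$ lies in $B_0$, in
$N^-_s(S)\setminus X$, or in one of the sets of Claim~3. Hence $B$ is null with a bound depending only on
$a,k,K$. It contains $N^-_z(\cB)\setminus X'$, which proves (c).

Let $uv$ be an arc of $L_1$ that leaves $X'$ and avoids $B$. Then $v\notin X_{a+1}$. If $u\in\Lambda_j$ for
some $0\le j\le a+1$, then $uv\in E_j$, and Claim~2 gives $v\in B_0$, a contradiction. So
$u\in X\setminus N^-_z(G)$, and $uv$ belongs to $L$ by admissibility.

Apply Lemma~\ref{lem:clean} to $L_1$ and $B$ with the colors $X$, $\Delta$ and $V\setminus X'$. The resulting
solution $L'$ is known on $X$ and satisfies (d). It crosses both $X$ and $X'$ a bounded number of times. By
Lemma~\ref{lem:dense}, $\alpha(D[\Delta])<a$. So $L'$ is known on $X'$ by (K2).
\end{proof}

\subparagraph{Proof of Theorem~\ref{thm:link}.}
We first define sets that measure progress. List the rigid $t$-sets as $W_1,\dots,W_T$, in nondecreasing order
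of the largest rank of an $s$-subset. If $W_i$ dominates an $s$-subset of $W_j$, then $i<j$. For
$0\le\theta\le T$, let $\cP_\theta$ be a kernel of $\{W_1,\dots,W_\theta\}$, and put
$P_\theta=N^-_z(\cP_\theta)$. Then $P_0=\emptyset$, and $V\setminus P_T$ is $K_0$-null.

If $Z$ is an $s$-subset of a member of $\cP_{\theta+1}$, all rigid $t$-subsets of $\In(Z)$ are among
$W_1,\dots,W_\theta$. By Lemma~\ref{lem:kernel},
\begin{equation}\label{eq:progress}
N^-_s(\cP_{\theta+1})\setminus P_\theta\quad\text{and}\quad
N^-_s(\cP_{\theta+1})\setminus P_{\theta+1}\quad\text{are $a2^tK_0$-null.}
\end{equation}

Put $r=a(a^2+a+1)+a$ and $K_2=aK_1+a2^tK_0$. We show that for some $C=C(a,k)$ and every $\theta\le T$ there is
a family $\cA$ of at most $r$ sets of size $t$ such that, for $X=N^-_z(\cA)$,
\begin{itemize}
\item[(I1)] $P_\theta\subseteq X$;
\item[(I2)] $N^-_s(\cA)\setminus X$ is $K_2$-null;
\item[(I3)] some solution is known on $X$ and crosses $X$ at most $C$ times.
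\end{itemize}
For $\theta=0$ take $\cA=\emptyset$. Given $\cA$ for $\theta<T$, we pass to $\theta+1$ in three steps.

\smallskip\noindent\emph{Step 1.}
Consider the rigid $t$-sets that dominate a $z$-subset of a member of $\cA$. Let $\{G_1,\dots,G_g\}$, $g\le a$,
be a kernel of this family, and let $S_i$ be such a $z$-subset dominated by $G_i$. Put
$X^0=X\cap\bigcup_iN^-_z(G_i)$. The set $X$ is a union of at most $r2^t$ sets $\In(Z)$ to which
Lemma~\ref{lem:kernel} applies. So $X\setminus X^0$ is $r2^tK_0$-null. By Lemma~\ref{lem:transfer}, some
solution is known on $X^0$ and crosses it a bounded number of times.

\smallskip\noindent\emph{Step 2.}
For $i=1,\dots,g$, apply Lemma~\ref{lem:absorb} to $X^{i-1}$, $G_i$ and $S_i$. This gives $\cB_i$, $X^i$ and a
solution known on $X^i$. By (I2), its hypothesis holds with $K=K_2+r2^tK_0$.

Initially every arc leaving $X^0$ has its tail in $\bigcup_jN^-_z(G_j)$. By (d) and induction, all but $iK^*$
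arcs of the $i$-th solution that leave $X^i$ have their tails in $\bigcup_{j>i}N^-_z(G_j)$. Thus the last
solution leaves $X^g$ at most $aK^*$ times.

\smallskip\noindent\emph{Step 3.}
Put $\cA'=\cB_1\cup\dots\cup\cB_g\cup\cP_{\theta+1}$ and $X'=N^-_z(\cA')$. Then $|\cA'|\le r$ and (I1) holds. Since
$G_i\in\cB_i$, property (a) gives $X^g\subseteq X'$. Now (b) and \eqref{eq:progress} give (I2).

As $P_\theta\subseteq X$, the difference $X'\setminus X^g$ is covered by the sets in (c), by
$P_{\theta+1}\setminus P_\theta$, and by $X\setminus X^0$. So it is $K_3$-null, where
$K_3=aK^*+(a+r)2^tK_0$. Lemma~\ref{lem:transfer} gives a solution known on $X'$ that crosses it at most
$2aK^*+k+4K_3'$ times. This bound does not depend on the bound in (I3) from which we started. We take it as $C$,
and the induction is complete.

\smallskip
For $\theta=T$, the set $V\setminus X$ is $K_0$-null. One more application of Lemma~\ref{lem:transfer} gives a
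solution known on $V$. In every application of a lemma, the simplicity of the sets, the numbers of crossing arcs
and the null bounds depended only on $a$ and $k$. Hence one constant $p$ suffices for all of them, and the
algorithm outputs a solution. If there is no linkage with the input pattern, the output cell stays empty. \qed

\subparagraph{Proof of Theorem~\ref{thm:cycle}.}
Use Theorem~\ref{thm:link} with $k=1$ to find a longest $(x,y)$-path for all $x,y\in V$. The longest of these is a
longest path of $D$. The longest among those for which $yx$ is an arc closes into a longest cycle. \qed

\section{Hardness for growing parameters}\label{sec:hard}

Neither $a$ nor $k$ can be made part of the input unless $\mathrm P=\mathrm{NP}$. For $k$, the existence of the
paths is NP-complete already on semicomplete digraphs~\cite{BT}. For $a$, standard padding gives the following.

\begin{proposition}
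For every $\varepsilon>0$, \textsc{Hamiltonian Cycle} is NP-complete on $n$-vertex digraphs of independence number
at most $n^\varepsilon$.
\end{proposition}
\begin{proof}
Given a digraph on $n_0$ vertices, split a vertex into $v^-$, which keeps its incoming arcs, and $v^+$, which keeps
its outgoing arcs. Add a complete digraph $Q$ on $\lceil(n_0+2)^{1/\varepsilon}\rceil$ vertices with
$\{v^-\}\to V(Q)\to\{v^+\}$. The new digraph has independence number at most $n_0+2$, and it is Hamiltonian exactly
when the original one is.
\end{proof}

\section{Conclusion}\label{sec:concl}

Our exponent comes from repeated use of Ramsey's theorem, so the algorithm is not practical even for $a=2$. Is there
an algorithm of small degree for this case, perhaps based on a structural description of the non-Hamiltonian
digraphs? We also do not know whether directed \textsc{Hamiltonian Cycle} is fixed-parameter tractable in the
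independence number, as it is on undirected graphs~\cite{FGSS}.

\end{document}
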